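\documentclass[a4paper,12pt]{amsart}

\usepackage{times}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{cor}{Corollary}[section]
\newtheorem{te}[cor]{Theorem}
\newtheorem{p}[cor]{Proposition}

\newcommand{\nz}{\mathbb{N}}
\newcommand{\vp}{\varepsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\st}{\operatorname{st}}

\begin{document}

\title[Isomorphisms of ultraproducts of McDuff factors]{Consistently, all isomorphisms of ultraproducts of McDuff factors are of product form}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

$\mathbf{Abstract.}$ It is consistent with ZFC that there is a free ultrafilter $\omega$ on $\nz$ for which every isomorphism between ultraproducts of separable McDuff factors is induced by a sequence of maps between the factors. For this ultrafilter we determine all automorphisms of $R^\omega$ and of the universal hyperlinear group $U(R^\omega)$.

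\tableofcontents

\section{Introduction}

A countable group is sofic when it embeds in a metric ultraproduct of finite symmetric groups, a \emph{universal sofic group} \cite{El-Sza}. For hyperlinear groups this role is played by the unitary group of $R^\omega$, the ultrapower of the hyperfinite II$_1$ factor. In both theories embeddings are compared up to conjugacy, so one wants to know what other symmetries the ambient object has. P\u aunescu proved that automorphisms of universal sofic groups are class-preserving \cite{Pa}, and Lupini treated ultraproducts of finite dimensional unitary groups \cite{Lu}. Under the Continuum Hypothesis all these objects have $2^{\mathfrak c}$ automorphisms (see \cite{Ca-Lu} and Chapter 16 of \cite{Fa}), of which only $\mathfrak c$ can be written coordinatewise. The problem raised in \cite{Pa} is what happens without CH.

For discrete structures, Shelah obtained in a model with $\mathfrak c=\aleph_3$ an ultrafilter for which all isomorphisms between ultraproducts of countable structures with the strong independence property are coordinatewise \cite{Sh3}. L\"ucke and Thomas applied this to algebraic ultraproducts of symmetric groups \cite{Lu-Th}. Recently De Bondt and Thom combined Shelah's theorem with locally testable codes to show that, consistently, some universal sofic group has only inner automorphisms \cite{DT3}. For reduced products over the Fr\'echet filter there are rigidity theorems under forcing axioms \cite{DT1,DT2}. We know of no such theorem for an ultraproduct of II$_1$ factors.

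Here we solve the problem for $R^\omega$, and for all ultraproducts of McDuff factors. After adding $\aleph_2$ Cohen reals to the constructible universe, there is a free ultrafilter $\omega$ with the following properties (Theorems \ref{main} and \ref{hyperfinite}).
\begin{enumerate}
\item If $M_k$ and $N_k$ are separable II$_1$ factors and the $M_k$ are McDuff, then every isomorphism $\Pi_{k\to\omega}M_k\to\Pi_{k\to\omega}N_k$ is induced by a sequence of maps between the unit balls.
\item Every automorphism of $R^\omega$ is induced by isomorphisms $p_kRp_k\to q_kRq_k$, where $p_k,q_k$ are projections whose traces tend to $1$.
\item If $N$ is a separable II$_1$ factor and $N^\omega\cong R^\omega$, then $N\cong R$.
\end{enumerate}
Under CH all three fail for every free ultrafilter (for the third, see \cite{FHS}). We deduce (2) and (3) from (1) using the Ulam stability of $R$, due to Alekseev and Thom \cite{AT2}.

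Local information, such as preservation of conjugacy classes, cannot give these statements. In the language recalled below, let $S$ be a non-internal set of nonstandard integers whose bounded initial parts are all internal. Conjugating the factors of $R=\bigotimes_i\mathbb M_2$ indexed by $S$ with a non-scalar symmetry defines an automorphism of $R^\omega$. It is inner on every ultraproduct of finite sets, but it is not coordinatewise, since otherwise $S$ would be internal. One can replace $S$ by a sequence of angles known only up to infinitesimal errors, and then there is no evident discrete structure to which Shelah's theorem applies. We therefore construct the ultrafilter directly.

The proof has two independent parts. In Section \ref{sec:def} we show, in ZFC, that in an ultraproduct of McDuff factors every ultraproduct of finite sets of unitaries is definable. Expanders were used to obtain definable subgroups in \cite{Th,AT1}, spectral gap to obtain definable subalgebras in \cite{Go}, and codes were brought into this subject in \cite{DT3}. In Section \ref{sec:iso} we prove a lifting theorem for isometries of arbitrary metric ultraproducts. Its strategy, to realize by a Cohen real a type whose image is omitted forever, is Shelah's \cite{Sh2,Sh3}.

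\subsection{Notation}

Apart from the ultraproducts, II$_1$ factors have separable predual. Isomorphisms of factors preserve the adjoint. We write $\tau$ for the trace, $E_Q$ for the conditional expectation onto a subalgebra $Q$, and $\mathbb M_n$ for the $n\times n$ matrices. The unitary group $U(M)$ carries the metric $d(u,v)=\|u-v\|_2$. Polar decomposition of $E_Q(u)$ gives
\begin{equation}\label{polar}
d(u,U(Q))\leqslant 2\|u-E_Q(u)\|_2,\qquad u\in U(M).
\end{equation}
A II$_1$ factor $M$ is \emph{McDuff} if $M\cong M\bar\otimes R$. All metric spaces have diameter at most $2$, and the distance to the empty set is taken to be $2$.

\subsection{Ultraproducts and maps of product form}

Let $\omega$ be a free ultrafilter on $\nz$. For sets $X_k$, denote by $X=\Pi_kX_k/\omega$ their ordinary ultraproduct. We write ${}^*\nz$ for the ultrapower of $\nz$ and $\st$ for the standard part. Ultraproducts of subsets, or of maps, are called \emph{internal}. Ultraproducts of finite sets are called \emph{pseudofinite}. Constructions with internal objects are performed at each coordinate $k$, which we usually suppress. By \emph{saturation} we mean the fact that a decreasing sequence of non-empty internal sets has non-empty intersection. The elements of these sets may themselves be internal sets or maps.

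If the $X_k$ are metric spaces, the metric ultraproduct $\hat X=\Pi_{k\to\omega}X_k$ is obtained from $X$ by identifying points at infinitesimal distance. We denote by $\hat x$ and $\hat E$ the images of a point and of a subset. If $E$ is internal then $\hat E$ is closed, by saturation.

A map $F:\hat X\to\hat Y$ is \emph{of product form} if there is an internal $h:X\to Y$ with $F(\hat x)=\widehat{h(x)}$ for all $x\in X$. Likewise, a bounded real function $f$ on $\hat X$ is of product form if $f(\hat x)=\st\varphi(x)$ for an internal $\varphi$. The next proposition holds, with the same proof, for real functions.

\begin{p}\label{limits}
Suppose that for every $\vp>0$ there is an internal $h$ with $d(F(\hat x),\widehat{h(x)})\leqslant\vp$ for all $x\in X$. Then $F$ is of product form.
\end{p}
\begin{proof}
Choose $h_n$ for $\vp=1/n$. The internal maps $h$ such that $d(h(x),h_m(x))<3/m$ for all $x$ and all $m\leqslant n$ form an internal set containing $h_n$. Any map in the intersection of these sets induces $F$.
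\end{proof}

\subsection{Definable functions}

Let $M_k$ be II$_1$ factors, $M$ their ordinary ultraproduct and $\cM=\Pi_{k\to\omega}M_k$ the tracial one. Then $\cM$ is a II$_1$ factor and $U(\cM)=\widehat{U(M)}$.

Start from the functions $\|P(x_1,\ldots,x_n)\|_2$ of unitary variables, where $P$ is a $*$-polynomial with coefficients in $\cM$. Close this class under continuous combinations, supremum and infimum over a unitary variable, and uniform limits. The resulting functions are called \emph{definable}. Isomorphisms carry definable functions to definable functions. By \L o\'s's theorem and Proposition \ref{limits}, definable functions are of product form.

A \emph{zero set} is the set of zeros of a non-negative definable function. Infima of definable functions are attained, by saturation. So zero sets are closed under projections, as well as under finite intersections. The following is standard (compare Section 9 of \cite{BBHU}).

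\begin{p}\label{distance}
Let $X\subset U(M)$ be internal. If $\hat X$ is a zero set, then $d(\cdot,\hat X)$ is definable.
\end{p}
\begin{proof}
Assume $X\neq\emptyset$, let $\hat X$ be the zero set of $f$, and fix $\vp>0$. Both $f$ and $d(\cdot,\hat X)$ are of product form. By saturation there is $\delta>0$ such that $f(y)<\delta$ implies $d(y,\hat X)<\vp$. Then
\[d(x,\hat X)-\vp\leqslant\inf_y\Big(d(x,y)+\frac2\delta f(y)\Big)\leqslant d(x,\hat X),\]
and the function in the middle is definable.
\end{proof}

\section{Defining ultraproducts of finite sets}\label{sec:def}

In this section $\omega$ is arbitrary. We define first matrix subalgebras, then cyclic groups, and finally all pseudofinite sets of unitaries. The starting point is the existence of quantum expanders.

\begin{te}[\cite{Ha}]\label{expanders}
There are $r\in\nz$ and $\kappa>0$ such that for every $n$ one can find unitaries $s_1,\ldots,s_r\in\mathbb M_n$ with
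\[\|x-\tau(x)1\|_2^2\leqslant\kappa\sum_{i=1}^r\|[x,s_i]\|_2^2\qquad\mbox{for all }x\in\mathbb M_n.\]
\end{te}

The cited paper gives this for large $n$. For the finitely many remaining dimensions one takes any irreducible tuple and increases $\kappa$.

Let $P\subset M$ be an internal unital copy of $\mathbb M_n$, with $n\in{}^*\nz$, and let $P'$ be its commutant in $M$. As $M=P\otimes P'$, Theorem \ref{expanders} provides $s_1,\ldots,s_r\in U(P)$ such that $\|x-E_{P'}(x)\|_2^2\leqslant\kappa\sum_i\|[x,s_i]\|_2^2$ for all $x\in M$. Together with \eqref{polar} this gives
\begin{equation}\label{commutant}
\widehat{U(P')}=\{x\in U(\cM):[x,\hat s_1]=\ldots=[x,\hat s_r]=0\}.
\end{equation}

\begin{p}\label{matrices}
For $P$ as above, $\widehat{U(P)}$ is a zero set.
\end{p}
\begin{proof}
By \eqref{commutant} and Proposition \ref{distance}, the function
\[f(x)=\sup_u\max\big\{0,\ \|[x,u]\|_2-2d(u,\widehat{U(P')})\big\}\]
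is definable. It vanishes exactly when $x$ commutes with $\widehat{U(P')}$. The commutant of $P'$ in $M$ is $P$, so $\|y-E_P(y)\|_2\leqslant\sup_{u\in U(P')}\|[y,u]\|_2$ for $y\in M$. By \eqref{polar}, the zero set of $f$ is $\widehat{U(P)}$.
\end{proof}

The next proof adapts the Fourier analysis of the linearity test in \cite{BCHKS}.

\begin{p}\label{cyclic}
Let $L\in{}^*\nz$ and $\rho\in U(M)$ satisfy $\rho^L=1$ and $\tau(\rho^j)=0$ for $0<j<L$. Then $\{\widehat{\rho^j}:1\leqslant j\leqslant L\}$ is a zero set.
\end{p}
\begin{proof}
Identify $\mathbb M_L$ with the operators on $\ell^2(\mathbb Z/L)$, and put $\lambda\delta_a=\delta_{a+1}$, $\mu\delta_a=e^{2\pi ia/L}\delta_a$. The minimal spectral projections of $\rho$ have trace $1/L$. So there is an internal unital copy of $\mathbb M_L\otimes\mathbb M_L$ in $M$ with $\rho=\lambda\otimes1$. In this copy let $\Sigma$ be the flip, and define $W$ by $W(\delta_a\otimes\delta_b)=\delta_a\otimes\delta_{a+b}$. Then
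\[W(\lambda^j\mu^l\otimes1)W^*=\lambda^j\mu^l\otimes\lambda^j.\]
Expand a unitary $u\in\mathbb M_L$ in the orthonormal basis $(\lambda^j\mu^l)$ as $u=\sum c_{j,l}\lambda^j\mu^l$. Since $\sum|c_{j,l}|^2=1$,
\[\operatorname{Re}\langle u\otimes u,W(u\otimes1)W^*\rangle=\sum_{j,l}|c_{j,l}|^2\operatorname{Re}c_{j,0}\leqslant\max_j\operatorname{Re}\langle u,\lambda^j\rangle.\]
Equivalently, $\min_j\|u-\lambda^j\|_2\leqslant\|u\otimes u-W(u\otimes1)W^*\|_2$. The right side vanishes for $u=\lambda^j$. Hence our set consists of those $x\in\widehat{U(\mathbb M_L\otimes1)}$ for which $x\hat\Sigma x\hat\Sigma=\hat Wx\hat W^*$. Now apply Proposition \ref{matrices}.
\end{proof}

We shall recover the members of a pseudofinite family only up to an unknown conjugation. To remove it, we need a finite tuple whose commutant commutes with the whole family.

\begin{p}\label{marking}
Let $L\in{}^*\nz$ be infinite and $m=(4L)^{L^2}$. Let $x_1,\ldots,x_L$ be an internal family of unitaries commuting with an internal unital copy $P\subset M$ of $\mathbb M_m$. Then the algebra internally generated by $P$ and the $x_j$ contains unitaries $s_1,\ldots,s_{r+1}$ such that any unitary of $\cM$ commuting with $\hat s_1,\ldots,\hat s_{r+1}$ commutes with every $\hat x_j$.
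\end{p}
\begin{proof}
On $L^2(M)$ consider $T=\frac1{4L}\sum_j(2+\Ad x_j+\Ad x_j^*)$. Then $0\leqslant T\leqslant1$ and
\[\sum_j\|[x_j,y]\|_2^2=4L\langle(1-T)y,y\rangle.\]
Put $n=L^2$. As $(1-t)t^{2n}\leqslant1/(2n)$ on $[0,1]$, we get $\|[x_j,T^ny]\|_2^2\leqslant2/L$ for every unitary $y$ and every $j$.

Write $T^n=\frac1m\sum_{i=1}^m\Ad w_i$, where the $w_i$ are words in the $x_j$ and their inverses. Take $s_1,\ldots,s_r\in U(P)$ as in \eqref{commutant}, and $s_{r+1}=\sum_iw_ie_{ii}$, where $e_{ii}$ are the diagonal matrix units of $P$. A unitary commuting with $\hat s_1,\ldots,\hat s_r$ is $\hat y$ for some $y\in U(P')$, and
\[\|y-T^ny\|_2^2\leqslant\frac1m\sum_i\|[y,w_i]\|_2^2=\|[y,s_{r+1}]\|_2^2.\]
Therefore $\|[x_j,y]\|_2\leqslant2\|[y,s_{r+1}]\|_2+\sqrt{2/L}$. This is infinitesimal if $\hat y$ also commutes with $\hat s_{r+1}$.
\end{proof}

We now store the family in a single unitary $Z$, by a non-commutative version of the Hadamard code.

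\begin{te}\label{definable}
Suppose that the factors $M_k$ are McDuff. Then $d(\cdot,\hat X)$ is definable for every pseudofinite set $X\subset U(M)$.
\end{te}
\begin{proof}
Assume $X\neq\emptyset$ and list it internally as $x_1,\ldots,x_L$, with repetitions if needed so that $L$ is infinite. We have $M_k\cong M_k\bar\otimes\bigotimes_i\mathbb M_2$. So, after moving the $x_j$ by infinitesimal amounts, we may assume that they commute with an internal unital copy of $R$, namely a far enough tail of this tensor product. In it choose commuting unital copies of
\[\mathbb M_m,\qquad \mathbb M_{r+3}^{\otimes L},\qquad \mathbb M_L,\]
where $m=(4L)^{L^2}$. Use the first one to obtain $s_1,\ldots,s_{r+1}$ from Proposition \ref{marking}.

Let $e^j_{pq}$, $0\leqslant p,q\leqslant r+2$, be the matrix units of the $j$-th factor of $\mathbb M_{r+3}^{\otimes L}$, and put $e_{pq}=e^L_{pq}$. Let $\rho$ be the product of the unitary that permutes these $L$ factors cyclically and the shift $\lambda\in\mathbb M_L$. Then $\rho$ satisfies the hypothesis of Proposition \ref{cyclic}, and $\rho^je_{pq}\rho^{-j}=e^j_{pq}$.

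Put $y_{j,0}=1$, $y_{j,p}=s_p$ for $1\leqslant p\leqslant r+1$, and $y_{j,r+2}=x_j$. Define the unitaries
\[C_j=\sum_{p=0}^{r+2}y_{j,p}\,e^j_{pp},\qquad W_j=C_1\cdots C_{j-1},\qquad Z=C_1\cdots C_L.\]
The matrix units $e^j_{pq}$ commute with all the $y_{i,p'}$, and with $C_i$ for $i\neq j$. Hence
\[Ze^j_{p0}Z^*=W_jC_je^j_{p0}C_j^*W_j^*=W_jy_{j,p}W_j^*\,e^j_{p0}.\]
So the $*$-polynomials
\[f_p(g)=\sum_{q=0}^{r+2}(g\hat e_{qp}g^*)\,\hat Z\,(g\hat e_{p0}g^*)\,\hat Z^*\,(g\hat e_{0q}g^*),\]
which do not depend on $j$, satisfy $f_p(\widehat{\rho^j})=\hat W_j\hat y_{j,p}\hat W_j^*$ for all $j$.

Consider the triples of unitaries $(x,g,w)$ in $\cM$ such that
\[g\in\{\widehat{\rho^j}:1\leqslant j\leqslant L\},\quad f_p(g)=w\hat s_pw^*\ \ (1\leqslant p\leqslant r+1),\quad f_{r+2}(g)=wxw^*.\]
They form a zero set, by Proposition \ref{cyclic}. It contains $(\hat x_j,\widehat{\rho^j},\hat W_j)$ for every $j$. Conversely, suppose it contains $(x,\widehat{\rho^j},w)$. Then $w^*\hat W_j$ commutes with all the $\hat s_p$, hence with $\hat x_j$, and $x=w^*\hat W_j\hat x_j\hat W_j^*w=\hat x_j$. Thus $\hat X$ is the projection of a zero set, and Proposition \ref{distance} applies.
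\end{proof}

\section{A theorem about isometries of ultraproducts}\label{sec:iso}

No operator algebras appear in this section. Let $X_k,Y_k$ be separable metric spaces, $F:\hat X\to\hat Y$ a surjective isometry and $0<\vp<1$.

We call $F$ \emph{tame} if $d(\cdot,F(\hat E))$ is of product form for every pseudofinite $E\subset X$. We call $F$ \emph{$\vp$-trivial} if there are a pseudofinite $K\subset X$ and an internal $h:X\to Y$ such that
\[d(F(\hat a),\widehat{h(a)})\leqslant2\vp\qquad\mbox{whenever }d(\hat a,\hat K)>\vp.\]

Let $S$ be the set of ordinals below $\aleph_2$ of cofinality $\aleph_1$. Let $V$ be a model of ZFC, CH and $\diamondsuit(S)$, for example the constructible universe. Let $V[G]$ be its extension by $\aleph_2$ Cohen reals.

\begin{te}\label{lifting}
In $V[G]$ there is a free ultrafilter $\omega$ on $\nz$ for which every tame isometry is $\vp$-trivial for every $\vp\in(0,1)$.
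\end{te}

Neither notion changes when $X_k,Y_k$ are replaced by dense subsets. So we assume that $X_k=Y_k=\nz$ as sets, with two sequences of pseudometrics. Then $X=Y={}^*\nz$ as sets.

A set $H$ \emph{separates} a pair $(C,D)$ if $C\subset H$ and $D\cap H=\emptyset$. A \emph{tower} is a sequence $(C_i,D_i)_{i<\aleph_1}$ of pairs of pseudofinite subsets of ${}^*\nz$, increasing in both coordinates. To a possible counterexample we shall attach a tower, and arrange that no pseudofinite set ever separates all of its pairs. Tameness will then produce such a set.

\subsection{Building a tower}

In this subsection we assume CH, and $\omega$ is any free ultrafilter. Let $F$ be tame and not $\vp$-trivial.

Let $\mathbb T$ be the ultrapower of the set of finite binary strings. An internal set $Q\subset\mathbb T$ is \emph{dense above} $s$ if every extension of $s$ has an extension in $Q$. It is \emph{large} if it is dense above some $s$, and \emph{small} otherwise. These are internal notions. A pseudofinite union of small sets is small.

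Fix an internal set $A\subset X$ that is maximal among those whose distinct points are at distance at least $\vp$. Each $t\in\mathbb T$ determines a pseudofinite set
\[A_t=\{a\in A:a<|t|,\ t(a)=1\}.\]
An \emph{approximation} is a tuple $(Q,E,E',C,D)$, where $Q$ is large and $E,E'\subset X$, $C,D\subset Y$ are pseudofinite, such that:
\begin{itemize}
\item[(A1)] $E\subset A_t$ and $d(c,A_t)\geqslant\vp/2$, for all $t\in Q$ and $c\in E'$;
\item[(A2)] $\hat C\subset F(\hat E)$ and $\hat D\subset F(\hat{E'})$.
\end{itemize}
An approximation is \emph{refined} by shrinking $Q$ and enlarging the other four sets.

\begin{p}\label{tower}
There are approximations $(Q_i,E_i,E_i',C_i,D_i)$, $i<\aleph_1$, each refining the earlier ones, such that:
\begin{itemize}
\item[(a)] for every internal map $g$ from $\mathbb T$ to the pseudofinite subsets of $Y$, there is $i$ such that $g(t)$ separates $(C_i,D_i)$ for no $t\in Q_i$;
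\item[(b)] every internal map on $\mathbb T$ with pseudofinite range is constant on some $Q_i$;
\item[(c)] for every $l\in{}^*\nz$, some $Q_i$ contains only strings longer than $l$.
\end{itemize}
\end{p}
\begin{proof}
We begin with $(\mathbb T,\emptyset,\emptyset,\emptyset,\emptyset)$. By CH there are $\aleph_1$ requirements. It is enough to show that countable chains have a common refinement, and that each requirement can be met by refining a given approximation.

Let $(Q_n,E_n,E_n',C_n,D_n)_{n\in\nz}$ be successive refinements. Largeness and (A1) are internal conditions, so saturation gives a triple $(Q,E,E')$ that satisfies them and refines all the triples $(Q_n,E_n,E_n')$. By tameness there is an internal $\varphi$ with $\st\varphi(b)=d(\hat b,F(\hat E))$. It is infinitesimal on every $C_n$. By saturation there is a pseudofinite $C$ such that, for every $n$, $C\supset C_n$ and $\varphi<1/n$ on $C$. Since $F(\hat E)$ is closed, $\hat C\subset F(\hat E)$. We obtain $D$ in the same way.

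Requirement (b) can be met because a pseudofinite partition of a large set has a large piece. Requirement (c) can be met because the strings of length at most $l$ form a small set.

Now fix $g$ as in (a) and an approximation $(Q,E,E',C,D)$, with $Q$ dense above $s$. Suppose that no refinement meets the requirement for $g$. We shall show that $F$ is $\vp$-trivial. For $a\in A$, $c\in X$ and $b\in Y$ put
\begin{align*}
N(a,b)&=\{t\in Q:a\in A_t,\ b\notin g(t)\};\\
N'(c,b)&=\{t\in Q:d(c,A_t)\geqslant\vp/2,\ b\in g(t)\}.
\end{align*}
If $\hat b=F(\hat a)$ then $N(a,b)$ is small. Otherwise $(N(a,b),E\cup\{a\},E',C\cup\{b\},D)$ would meet the requirement. Similarly, if $\hat b=F(\hat c)$ then $N'(c,b)$ is small, as otherwise we could use $(N'(c,b),E,E'\cup\{c\},C,D\cup\{b\})$.

Let $K=\{a\in A:a<|s|\}$ and choose an internal $\psi$ with $\st\psi(b)=d(\hat b,F(\hat K))$. For $a\in A\setminus K$ define
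\[\Gamma(a)=\{b\in Y:\psi(b)>2\vp/3\mbox{ and }N(a,b)\mbox{ is small}\}.\]
The map $\Gamma$ is internal. Also $\Gamma(a)\neq\emptyset$, because it contains every representative of $F(\hat a)$.

Take any $b\in\Gamma(a)$ and write $\hat b=F(\hat c)$. We claim that $d(a,c)<\vp/2$. Suppose not. There is at most one $a'\in A$ with $d(a',c)<\vp/2$. If it exists, it differs from $a$, and it lies outside $K$ because $d(\hat c,\hat K)\geqslant2\vp/3$. So $s$ has an extension $s'$ with $s'(a)=1$, and with $s'(a')=0$ if $a'$ exists. Every $t\in Q$ extending $s'$ satisfies $a\in A_t$ and $d(c,A_t)\geqslant\vp/2$. It therefore belongs to $N(a,b)\cup N'(c,b)$. This union is small, while $Q$ is dense above $s'$. The claim follows.

Finally, for $x\in X$ let $a(x)$ be the least $a\in A$ with $d(x,a)<\vp$. It exists by maximality of $A$. Put $h(x)=\min\Gamma(a(x))$ if $a(x)\notin K$, and $h(x)=0$ otherwise. If $d(\hat x,\hat K)>\vp$ then $a(x)\notin K$, and the claim gives $d(F(\hat x),\widehat{h(x)})\leqslant3\vp/2$. So $F$ is $\vp$-trivial, contrary to our assumption.
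\end{proof}

\subsection{Two facts about Cohen reals}

From now on we work in $V[G]$. Let $V_\alpha$ be the extension of $V$ by the first $\alpha$ Cohen reals. We regard sequences of strings, of finite sets or of pseudometrics on $\nz$, and relations on such countable sets, as reals.

Let $\cR_\alpha$ be the set of reals of $V_\alpha$ when $\alpha$ is zero or a successor, and $\cR_\alpha=\bigcup_{\beta<\alpha}\cR_\beta$ when $\alpha$ is a limit. These sets, for $\alpha<\aleph_2$, have cardinality $\aleph_1$ and exhaust the reals. For $\alpha\in S$, the set $\cR_\alpha$ consists of all reals of $V_\alpha$, and $V_\alpha$ satisfies CH. The first fact is the usual preservation of diamond.

\begin{p}\label{guess}
There are $Z_\alpha\in V_\alpha$, $\alpha\in S$, such that for every set of reals $Z$ the set $\{\alpha\in S:Z\cap\cR_\alpha=Z_\alpha\}$ is stationary.
\end{p}
\begin{proof}
In $V$, let $\Omega$ be the set of pairs $(\dot x,p)$, where $\dot x$ is a nice name for a real and $p$ is a Cohen condition. Let $\Omega_\alpha$ consist of the pairs involving only the first $\alpha$ coordinates. Then $|\Omega_\alpha|=\aleph_1$, and $\Omega_\alpha=\bigcup_{\beta<\alpha}\Omega_\beta$ for $\alpha\in S$. So $\diamondsuit(S)$ gives sets $\dot Z_\alpha\subset\Omega_\alpha$ guessing every subset of $\Omega$ stationarily often. Let $Z_\alpha$ be the value of the name $\dot Z_\alpha$.

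Given a name $\dot Z$ for $Z$, put $\Lambda=\{(\dot x,p):p\Vdash\dot x\in\dot Z\}$. For each $\dot x$ fix a maximal antichain deciding $\dot x\in\dot Z$. It is countable. So for all $\alpha\in S$ in some club, the antichains of the names occurring in $\Omega_\alpha$ involve only the first $\alpha$ coordinates. For such an $\alpha$, the equality $\dot Z_\alpha=\Lambda\cap\Omega_\alpha$ implies $Z_\alpha=Z\cap\cR_\alpha$. Cohen forcing preserves stationary sets, and we are done.
\end{proof}

The second fact is a form of the weak Freese--Nation property of $\mathcal P(\nz)$ in the Cohen model \cite{FKS}. Below, $g$ denotes a function assigning a finite set $g(k,t)\subset\nz$ to each $k\in\nz$ and each finite string $t$.

\begin{p}\label{countable}
Let $\alpha<\aleph_2$ and $I\subset\nz$. Let $(x_k)$ be a sequence of strings and $(H_k)$ a sequence of finite subsets of $\nz$. There is a countable family of functions $g\in\cR_\alpha$ with the following property. If $\Theta\in\cR_\alpha$ is a relation and $(k,x_k,H_k)\in\Theta$ for all $k\in I$, then some $g$ in the family satisfies $(k,x_k,g(k,x_k))\in\Theta$ for all $k\in I$.
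\end{p}
\begin{proof}
The set $\cR_\alpha$ is the union of the reals of countably many models $V_\beta$, so it is enough to treat one of them. The data $I,(x_k),(H_k)$ lie in an extension of $V_\beta$ by a countable forcing. For each condition $p$ of this forcing define in $V_\beta$
\[\Theta_p=\{(k,t,H):\mbox{some }q\leqslant p\mbox{ forces }k\in\dot I,\ \dot x_k=t,\ \dot H_k=H\}.\]
Choose $g_p\in V_\beta$ such that $(k,t,g_p(k,t))\in\Theta_p$ whenever $(k,t,H)\in\Theta_p$ for some $H$. Let $\Theta\in V_\beta$ satisfy the hypothesis, and let $p$ be a condition in the generic filter forcing this. Then $\Theta_p\subset\Theta$, and $(k,x_k,H_k)\in\Theta_p$ for $k\in I$. So $g_p$ works.
\end{proof}

\subsection{Constructing the ultrafilter}

\begin{proof}[Proof of Theorem \ref{lifting}]
We construct an increasing chain of free ultrafilters $\cU_\alpha$ on the Boolean algebras $\mathcal P(\nz)\cap\cR_\alpha$, $\alpha<\aleph_2$. Their union will be $\omega$.

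An isometry is described by an ultrafilter, two sequences of pseudometrics, and a map $\nz^\nz\to\nz^\nz$ inducing it. We code these data, together with a number $\vp$, by one set of reals, using a recursive pairing. Call $\alpha$ \emph{active} if $\alpha\in S$ and $Z_\alpha$ codes data whose ultrafilter is $\cU_\alpha$ and which describe, in $V_\alpha$, a tame isometry that is not $\vp$-trivial. At an active stage we apply Proposition \ref{tower} inside $V_\alpha$. We \emph{attach} to $\alpha$ the resulting tower $(C_i,D_i)$, and fix representing sequences $(Q_{i,k})_k$, $(C_{i,k})_k$, $(D_{i,k})_k$ in $\cR_\alpha$.

Given an attached tower and a sequence $H=(H_k)$ of finite sets, put
\[B(H,i)=\{k:H_k\mbox{ does not separate }(C_{i,k},D_{i,k})\}.\]
These sets increase with $i$, modulo the ultrafilter of the stage to which the tower is attached. For every tower attached to a stage before $\alpha$ we maintain two conditions:
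\begin{itemize}
\item[(i)] some sequence $K\in\cR_\alpha$ of finite sets contains every $C_i\cup D_i$ modulo $\cU_\alpha$;
\item[(ii)] for every sequence $H\in\cR_\alpha$ of finite sets there is $i$ with $B(H,i)\in\cU_\alpha$.
\end{itemize}
Choose $\cU_0$ arbitrarily. At limit stages take unions, which preserves both conditions. The passage from $\alpha$ to $\alpha+1$ has two steps.

\medskip
\emph{Step 1: adding a string.} If $\alpha$ is active, use the next Cohen real to get a sequence of strings $x=(x_k)\in\cR_{\alpha+1}$ that is Cohen generic over $V_\alpha$. The sets
\begin{equation}\label{generators}
\{k\in J:x_k\in Q_{j,k}\},\qquad J\in\cU_\alpha,\ j<\aleph_1,
\end{equation}
are infinite by genericity, since $Q_{j,k}\neq\emptyset$ for infinitely many $k\in J$. They are also downward directed. Let $\cF$ be the filter they generate. If $\alpha$ is not active, let $x_k$ be the empty string and $Q_{j,k}=\{x_k\}$, and define $\cF$ in the same way. In both cases $\cF\supset\cU_\alpha$.

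Write $g(x)$ for the sequence $(g(k,x_k))_k$. We claim that for every tower attached to a stage $\leqslant\alpha$,
\begin{equation}\label{star}
\mbox{for every }g\in\cR_\alpha\mbox{ there is }i\mbox{ with }B(g(x),i)\in\cF.
\end{equation}
If $\alpha$ is not active, this is (ii). If $\alpha$ is active, it holds for the new tower by Proposition \ref{tower}(a). For an older tower take $K$ as in (i). By Proposition \ref{tower}(b), the internal map $t\mapsto g(t)\cap K$ is constant on some $Q_j$, with value represented by a sequence $H\in\cR_\alpha$. Since $K$ contains $C_i\cup D_i$, the sets $B(g(x),i)$ and $B(H,i)$ agree modulo $\cF$. Now \eqref{star} follows from (ii).

\medskip
\emph{Step 2: treating the other new reals.} List in type $\aleph_1$ all pairs consisting of a tower attached to a stage $\leqslant\alpha$ and a sequence $H\in\cR_{\alpha+1}$ of finite sets. We go through the list, adding for each pair one set $B(H,i)$ to the filter. We must show that this can be done keeping the filter proper.

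When a pair is reached, the current proper filter $\cF'$ is generated by $\cF$ and a countable family $\mathcal I$, which we may take to contain $\nz$ and to be closed under finite intersections. Apply Proposition \ref{countable} to $x$, $H$ and each $I\in\mathcal I$. This gives countably many functions $g$. By \eqref{star} and monotonicity, there is a single $i<\aleph_1$ with $B(g(x),i)\in\cF$ for all of them.

Suppose that $B(H,i)$ is disjoint from a member of $\cF'$. Then there are $I\in\mathcal I$ and $J,j$ as in \eqref{generators} such that, for all $k\in I$, the triple $(k,x_k,H_k)$ belongs to
\[\Theta=\{(k,t,H'):\mbox{if }k\in J\mbox{ and }t\in Q_{j,k}\mbox{, then }H'\mbox{ separates }(C_{i,k},D_{i,k})\}.\]
As $\Theta\in\cR_\alpha$, one of our functions $g$ satisfies $(k,x_k,g(k,x_k))\in\Theta$ for all $k\in I$. This says that
\[I\cap\{k\in J:x_k\in Q_{j,k}\}\cap B(g(x),i)=\emptyset.\]
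All three sets belong to $\cF'$, a contradiction. So $B(H,i)$ can be added.

At the end of the list, extend the filter to an ultrafilter $\cU_{\alpha+1}$ on $\mathcal P(\nz)\cap\cR_{\alpha+1}$. Condition (ii) holds by construction. For a new tower, (i) holds with $K_k=\{0,\ldots,|x_k|\}$, by Proposition \ref{tower}(c). This completes the construction.

\medskip
\emph{Verification.} Suppose that, for $\omega$, some tame isometry $F$ is not $\vp$-trivial. Let $Z$ code the corresponding data. Consider the second order arithmetic of $V[G]$, expanded by these data. Being a surjective isometry, tameness, $\vp$-triviality and the relation $\hat C\subset F(\hat E)$ are all expressible in this structure, since internal sets and maps are represented by reals. For a club of $\alpha$, the set $\cR_\alpha$ gives an elementary substructure. By Proposition \ref{guess} there is such an $\alpha\in S$ with $Z\cap\cR_\alpha=Z_\alpha$.

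This $\alpha$ is active. The approximations chosen at stage $\alpha$ still satisfy (A1) in the full ultraproduct, by \L o\'s's theorem, and they satisfy (A2) for $F$, by elementarity. The string $x$ added at this stage lies in every $Q_i$. So $E_i\subset A_x$, and all points of $E_i'$ are at distance at least $\vp/2$ from $A_x$.

By tameness there is an internal $\varphi$ with $\st\varphi(b)=d(\hat b,F(\widehat{A_x}))$. Then $\st\varphi=0$ on every $C_i$, and $\st\varphi\geqslant\vp/2$ on every $D_i$. With $K$ as in (i), the pseudofinite set
\[H=\{b\in K:\varphi(b)<\vp/4\}\]
separates every pair $(C_i,D_i)$. It is represented by a sequence in $\cR_\beta$ for some $\beta>\alpha$, which contradicts (ii).
\end{proof}

\section{The main result}

In this section we work in $V[G]$, and $\omega$ is the ultrafilter of Theorem \ref{lifting}. We write $(M)_1$ for the operator norm unit ball of $M$.

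\begin{te}\label{main}
Let $M_k$ and $N_k$ be separable II$_1$ factors, with every $M_k$ McDuff. For every isomorphism $\Phi:\Pi_{k\to\omega}M_k\to\Pi_{k\to\omega}N_k$ there are maps $\theta_k:(M_k)_1\to(N_k)_1$ such that
\[\Phi(\Pi_{k\to\omega}x_k)=\Pi_{k\to\omega}\theta_k(x_k)\qquad\mbox{for all }x_k\in(M_k)_1.\]
\end{te}
\begin{proof}
Denote the two ultraproducts by $\cM$ and $\cN$. The isomorphism preserves the trace, so it restricts to a surjective isometry $F:U(\cM)\to U(\cN)$. Let $E\subset U(M)$ be pseudofinite. By Theorem \ref{definable}, $d(\cdot,\hat E)$ is definable in $\cM$. Hence $d(\cdot,F(\hat E))$ is definable in $\cN$, and therefore of product form. So $F$ is tame.

Fix $\vp\in(0,1)$. By Theorem \ref{lifting}, $F$ is $\vp$-trivial, with witnesses $K$ and $h$. Every II$_1$ factor contains a sequence of unitaries tending weakly to $0$, and their distance to any fixed unitary tends to $\sqrt2$. So for each $u\in U(M)$ we can choose internally $v\in U(M)$ with $d(v,K)\geqslant1$ and $d(v^*u,K)\geqslant1$. Put $h'(u)=h(v)h(v^*u)$. As $F$ is multiplicative and the metric is bi-invariant,
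\[d(F(\hat u),\widehat{h'(u)})\leqslant4\vp\qquad\mbox{for all }u\in U(M).\]
By Proposition \ref{limits}, $F$ is induced by maps $h_k:U(M_k)\to U(N_k)$. Every $x\in(M_k)_1$ is the average of two unitaries $u,v$. Choose such a pair and put $\theta_k(x)=(h_k(u)+h_k(v))/2$.
\end{proof}

For the hyperfinite factor the maps $\theta_k$ can be replaced by isomorphisms. Call $\theta:(R)_1\to(N)_1$ a \emph{$\delta$-homomorphism} if each of
\begin{gather*}
\theta(x+y)-\theta(x)-\theta(y),\qquad\theta(cx)-c\theta(x),\qquad\theta(xy)-\theta(x)\theta(y),\\
\theta(x^*)-\theta(x)^*,\qquad\theta(1)-1
\end{gather*}
has $2$-norm at most $\delta$, whenever $|c|\leqslant1$ and the arguments are in the unit ball. We view $N$ as a corner of $N\bar\otimes B(\ell^2)$, with the trace normalized so that $1_N$ has trace $1$.

\begin{te}[\cite{AT2}, Theorem A]\label{ulam}
For every $\vp>0$ there is $\delta>0$ with the following property. For every II$_1$ factor $N$ and every $\delta$-homomorphism $\theta:(R)_1\to(N)_1$, there are a finite projection $f$ and a unital normal $*$-homomorphism $\psi:R\to f(N\bar\otimes B(\ell^2))f$ such that $\|\theta(x)-\psi(x)\|_2\leqslant\vp$ for all $x\in(R)_1$.
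\end{te}

To make $\psi$ surjective we use Christensen's averaging argument \cite{Ch}. Compare Section 5 of \cite{AT2}, where it is shown that a factor approximately isomorphic to $R$ is isomorphic to $R$.

\begin{p}\label{onto}
Let $Q\subset N$ be II$_1$ factors with $\|u-E_Q(u)\|_2\leqslant\eta<1/2$ for all $u\in U(N)$. Then there is a projection $q\in Q'\cap N$ with $\tau(q)\geqslant1-3\eta^2$ and $qNq=Qq$.
\end{p}
\begin{proof}
Let $\langle N,e\rangle=(JQJ)'$ be the basic construction on $L^2(N)$, with its trace $\Tr$, and let $\xi$ be the trace vector. For $u\in U(N)$ we have $\langle ueu^*\xi,\xi\rangle=\|E_Q(u^*)\|_2^2\geqslant1-\eta^2$. Let $z$ be the element of least $\|\cdot\|_{2,\Tr}$ in the weakly closed convex hull of the projections $ueu^*$. Then $0\leqslant z\leqslant1$, $\Tr(z)\leqslant1$, and $z$ commutes with $N$. So $z=Jz_0J$ with $z_0\in Q'\cap N$, and $\tau(z_0)=\langle z\xi,\xi\rangle\geqslant1-\eta^2$.

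Let $q$ be the spectral projection of $z_0$ for $[2/3,1]$. Then $1-\tau(q)\leqslant3\eta^2$ and $\Tr(JqJ)\leqslant3/2$. By the local index formula, $[qNq:Qq]=\tau(q)\Tr(JqJ)<2$. A subfactor of index less than $2$ is the whole factor \cite{Jo}.
\end{proof}

\begin{te}\label{hyperfinite}
Let $N_k$ be separable II$_1$ factors and $\Phi:R^\omega\to\Pi_{k\to\omega}N_k$ an isomorphism. Then for $\omega$-almost all $k$ there are projections $p_k\in R$, $q_k\in N_k$ and an isomorphism $\alpha_k:p_kRp_k\to q_kN_kq_k$, such that $\lim_{k\to\omega}\tau(p_k)=\lim_{k\to\omega}\tau(q_k)=1$ and
\begin{equation}\label{form}
\Phi(\Pi_{k\to\omega}x_k)=\Pi_{k\to\omega}\alpha_k(p_kx_kp_k)
\end{equation}
for all bounded sequences $(x_k)$. In particular, $N_k\cong R$ for $\omega$-almost all $k$.
\end{te}
\begin{proof}
All limits are along $\omega$. Take $\theta_k$ from Theorem \ref{main}. They are $\delta_k$-homomorphisms with range $\delta_k$-dense in $(N_k)_1$, for some $\delta_k\to0$. Otherwise a sequence of counterexamples would show that $\Phi$ is not a surjective unital $*$-homomorphism.

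Theorem \ref{ulam} gives, for almost all $k$, unital embeddings $\psi_k$ of $R$ into corners $\tilde N_k=f_k(N_k\bar\otimes B(\ell^2))f_k$, with $\|\psi_k(x)-\theta_k(x)\|_2\to0$ uniformly on $(R)_1$. In particular $\|f_k-1_{N_k}\|_2\to0$. It follows that $\psi_k(R)\subset\tilde N_k$ satisfies the hypothesis of Proposition \ref{onto} with constants $\eta_k\to0$. Cutting by the projection obtained there, we may assume that $\psi_k$ is onto $\tilde N_k$.

Equivalent finite projections that are close in $2$-norm are conjugate by a unitary close to $1$ in $2$-norm. So we may also assume that $f_k\leqslant1_{N_k}$ or $f_k\geqslant1_{N_k}$. Let $q_k$ be the smaller of the two, let $p_k=\psi_k^{-1}(q_k)$, and let $\alpha_k$ be the restriction of $\psi_k$ to $p_kRp_k$. Then \eqref{form} holds. The last assertion follows because every II$_1$ amplification of $R$ is isomorphic to $R$.
\end{proof}

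Conversely, for any free ultrafilter, any such data define an isomorphism by \eqref{form}. So for our $\omega$, Theorem \ref{hyperfinite} lists exactly the automorphisms of $R^\omega$. The corners cannot be dropped, since the compression of $R$ to a proper corner is never uniformly close to an isomorphism (Section 2.1 of \cite{AT2}).

\begin{cor}
Every automorphism of the abstract group $U(R^\omega)$ is given by \eqref{form}, where the $\alpha_k:p_kRp_k\to q_kRq_k$ are linear or conjugate-linear isomorphisms. In particular, this universal hyperlinear group has exactly $\mathfrak c$ automorphisms.
\end{cor}
\begin{proof}
By Dye's theorem \cite{Dy}, an automorphism of the unitary group of a II$_1$ factor has the form $u\mapsto\chi(u)\Phi(u)$. Here $\Phi$ is a linear or conjugate-linear $*$-automorphism, and $\chi$ is a homomorphism to the circle. The unitary group of a II$_1$ factor is perfect \cite{Br}, so $\chi=1$. If $\Phi$ is conjugate-linear, compose it with the ultrapower of entrywise conjugation on $R=\bigotimes_i\mathbb M_2$. Now apply Theorem \ref{hyperfinite}. There are $\mathfrak c$ sequences $(p_k,q_k,\alpha_k)$, and already $\mathfrak c$ inner automorphisms.
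\end{proof}

Under CH, $R^\omega$ has $2^{\mathfrak c}$ automorphisms for every free ultrafilter. So, provided ZFC is consistent, the existence of a free ultrafilter for which all automorphisms of $R^\omega$ have the form \eqref{form} is independent of ZFC.

The McDuff property was used only to find large matrix algebras commuting with a given pseudofinite set. Our argument does not decide whether Theorem \ref{main} can hold for all II$_1$ factors, or for ultraproducts of matrix algebras.

\end{document}
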